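\documentclass[draftclsnofoot,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tX}{\tilde{X}}
\newcommand{\tS}{\tilde{S}}
\newcommand{\bu}{\boldsymbol{u}}
\newcommand{\btx}{\tilde{\boldsymbol{x}}}
\newcommand{\Cfb}{C_q^{\mathrm{fb}}}

\begin{document}

\title{A Single-Letter Formula for the Mismatch Capacity with Feedback}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Communication over a discrete memoryless channel with noiseless feedback and a prescribed additive decoding metric $q$ is considered. The capacity of this system was known for the maximum likelihood metric and for the erasures-only metric. We determine it for every channel and every metric. If some input letter has a positive expected metric advantage over another, the capacity is the maximum of $I(X;Y|\tX)$ over Markov chains $\tX-X-Y$ with $\E q(X,Y)\geq \E q(\tX,Y)$. The remaining cases are solved as well. It follows that feedback restores the full Shannon capacity of every binary-input channel whose mismatch capacity is positive, and that in general the capacity with feedback can lie strictly between the mismatch capacity and the Shannon capacity. Under a positivity condition, the mismatch is shown to cost nothing even in the second-order term. Finally, we characterize the channels and real-valued metrics for which the strong converse holds, and show that it can fail for a binary symmetric channel.
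\end{abstract}

\section{Introduction}

A receiver is often built for a channel other than the one it faces. In the usual model of this situation, it adds up a fixed metric $q(x,y)$ along each codeword and selects the largest sum. The best rate that a code designer can achieve with this receiver on a discrete memoryless channel (DMC) $W$ is the mismatch capacity $C_q(W)$.

The basic lower bound on $C_q(W)$, known as the LM rate, is due to Csisz\'ar and K\"orner \cite{CK81} and to Hui \cite{Hui}. Csisz\'ar and Narayan \cite{CN} proved that it is positive whenever $C_q(W)$ is, and improved it by coding over product alphabets. Lapidoth \cite{LapMAC} improved it by multi-user techniques. It is not tight even for binary inputs \cite{SSMG,Sca26}. Multi-letter converses appear in \cite{SB13,SB18}, and single-letter upper bounds in \cite{KG,SB20}. Stochastic decoders were treated recently in \cite{MG}. No single-letter formula for $C_q(W)$ is known; see \cite{Mono} for a survey.

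Feedback can turn such a problem into a solvable one, as Shannon \cite{Sha} found for the zero-error capacity. To our knowledge, however, the mismatch capacity with feedback has been determined for only two metrics. For the maximum likelihood (ML) metric it is the Shannon capacity $C(W)$ \cite{Sha}. For the erasures-only metric, Bunte and Lapidoth \cite{BL} showed that it is $C(W)$ if the capacity without feedback is positive, and zero otherwise; see also \cite{NZ}. Their theorem is the closest earlier result to ours. Shayevitz and Feder \cite{SF11} analyzed one particular feedback scheme under a channel model mismatch, without optimizing over encoders.

In this paper, the problem is solved for all DMCs and all additive metrics. The answer is the value of a finite-dimensional concave program. Unlike the two known cases, it need not be zero or $C(W)$. We also find the rate above which the error probability must tend to one, and show that for a broad class of metrics the normal approximation of the matched channel remains valid.

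Our starting point is the idea behind Somekh-Baruch's general formula \cite{SB13}: the performance of a given code is read off from a comparison of the transmitted codeword with one more codeword, drawn independently from the same code. With feedback, we draw a second \emph{message}. Its letters depend on the channel outputs, but only causally. They can therefore serve both as the competitor that has to be beaten and as a time-sharing sequence in the Verd\'u--Han bound \cite{VH}. This double role produces the single-letter expression.

The direct part uses a block code repeatedly, as in the product constructions of \cite{CN,SB13}, and moves all discarded messages onto one common word. It ends with a short stage in the spirit of the confirmation phases of \cite{YI,BL}. The second-order result builds on posterior matching \cite{Hor,SF11} with random shifts \cite{LEG,SF16}. None of our proofs depends on the product-space conjecture of \cite{CN}.

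Sections \ref{sc:not} and \ref{sc:pre} fix the notation and state the problem. Section \ref{sc:main} proves the capacity formula. Section \ref{sc:special} contains special cases and extensions, including metrics that take the value $-\infty$. Section \ref{sc:second} treats the second-order rate, and Section \ref{sc:strong} the strong converse. Section \ref{sc:con} concludes the paper.

\section{Notation}\label{sc:not}

Random variables are written in capitals and their values in lower case, and $y^i=(y_1,\dots,y_i)$. Logarithms are natural. The alphabets $\calX$ and $\calY$ are finite, except in Proposition \ref{pr:nn}. We write $W_a$ for the distribution $W(\cdot|a)$. For an input distribution $P$, the output distribution is $PW$ and the mutual information is $I(P,W)$. Relative entropy is denoted by $D(\cdot\|\cdot)$, and the indicator of an event by $1\{\cdot\}$.

Except in Theorem \ref{th:inf}, the metric $q:\calX\times\calY\to\mathbb{R}$ is real-valued. We fix $\Delta>0$ such that $|q(a,y)-q(b,y)|\leq\Delta$ for all $a,b,y$.

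\section{Preliminaries}\label{sc:pre}

\begin{definition}
An $(n,M)$ feedback code consists of maps $f_i:\{1,\dots,M\}\times\calY^{i-1}\to\calX$, $1\leq i\leq n$. The message $S$ is uniform on $\{1,\dots,M\}$, and the $i$th input of the DMC is $X_i=f_i(S,Y^{i-1})$.
\end{definition}

The decoder assigns to each message the \emph{score}
\begin{equation}\label{eq:score}
q_n(m,y^n)=\sum_{i=1}^n q\big(f_i(m,y^{i-1}),y_i\big).
\end{equation}
It outputs $\hat S=m$ if the score of $m$ is strictly larger than all others, and declares an error if there is no such message. For $q=\log V$, this is ML decoding of the feedback code for the presumed channel $V$. Let $P_e$ be the probability that the decoder does not output $S$. Breaking ties uniformly would reduce $P_e$ by a factor of at most two, so it would not change the capacity.

\begin{definition}
A rate $R\geq0$ is achievable if there are $(n,M_n)$ feedback codes with $M_n\geq e^{nR}$ for all large $n$ and $P_e\to0$. The mismatch capacity with feedback, $\Cfb(W)$, is the supremum of the achievable rates.
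\end{definition}

As in the definition of $C_q(W)$, the code may depend on both $W$ and $q$. Only the decision rule is prescribed, and the complexity of the maps $f_i$ is not restricted.

For letters $a,b\in\calX$, define the expected advantage of $a$ over $b$ when $a$ is sent:
\begin{equation}
d(a,b)=\sum_y W(y|a)\,[q(a,y)-q(b,y)].
\end{equation}

\begin{definition}
The ordered pair $(a,b)$ is \emph{neutral} if $q(a,y)=q(b,y)$ for every $y$ with $W(y|a)>0$. We set
\begin{equation}
d^*=\max\{d(a,b):\ (a,b)\text{ is not neutral}\},
\end{equation}
with $d^*=-\infty$ if all pairs are neutral.
\end{definition}

Every pair $(a,a)$ is neutral, and neutral pairs have $d(a,b)=0$. If $d(a,b)=0$ and the pair is not neutral, then $q(a,Y)-q(b,Y)$ has positive variance under $W_a$.

\section{A Formula for the Mismatch Capacity with Feedback}\label{sc:main}

A distribution $P_{X\tX}$ on $\calX\times\calX$ defines a triple $(X,\tX,Y)$ with law $P_{X\tX}(a,b)W(y|a)$. Maximizing over $P_{X\tX}$, let
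\begin{align}
F&=\max\big\{I(X;Y|\tX):\ \E q(X,Y)\geq\E q(\tX,Y)\big\},\label{eq:F}\\
F_0&=\max\big\{I(X;Y|\tX):\ q(X,Y)=q(\tX,Y)\text{ almost surely}\big\}.\label{eq:F0}
\end{align}

\begin{theorem}\label{th:main}
For every DMC $W$ and every real-valued metric $q$,
\begin{equation}
\Cfb(W)=\begin{cases}F,& d^*>0,\\ F_0,& d^*=0,\\ 0,& d^*<0.\end{cases}
\end{equation}
If $d^*>0$, every rate below $F$ is achievable with exponentially small error probability.
\end{theorem}

Three remarks precede the proof.
\begin{itemize}
\item The first case is the main one. It contains every pair $(W,q)$ with $C_q(W)>0$; see the proof of Corollary \ref{cr:shannon}.
\item The variable $\tX$ is the letter assigned to messages that have already been ruled out. The constraint in \eqref{eq:F} says that these messages do not gain on the true one.
\item The function $I(X;Y|\tX)=H(Y|\tX)-H(Y|X)$ is continuous and concave in $P_{X\tX}$. For $c:\calX^2\to\mathbb{R}$ vanishing on the diagonal, put
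\begin{equation}
F(c)=\max\{I(X;Y|\tX):\ \E c(X,\tX)\geq0\}.
\end{equation}
The choice $\tX=X$ is always feasible. We have $F=F(d)$ and $F_0=F(c_0)$, where $c_0(a,b)=-1\{(a,b)\text{ is not neutral}\}$.
\end{itemize}

\begin{proof}
\textbf{Converse part.} Fix an $(n,M)$ feedback code. Draw a second message $\tS$ uniformly and independently of $(S,Y^n)$, and set
\begin{equation}
\tX_i=f_i(\tS,Y^{i-1}),\qquad Z_j=\sum_{i=1}^j[q(X_i,Y_i)-q(\tX_i,Y_i)].
\end{equation}
Given $(S,\tS,Y^{i-1})$, the pair $(X_i,\tX_i)$ is determined and $Y_i$ has distribution $W_{X_i}$. All martingales in this part refer to the filtration generated by $(S,\tS,Y^i)$. In particular,
\begin{equation}
G_j=Z_j-\sum_{i=1}^jd(X_i,\tX_i)
\end{equation}
is a martingale with increments bounded by $2\Delta$. Azuma's inequality gives
\begin{equation}\label{eq:azuma}
\Pr\{|G_n|\geq u\}\leq2e^{-u^2/(8n\Delta^2)},\qquad u>0.
\end{equation}
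Let $\calA_n=\{\hat S=S,\ Z_n>0\}$. The first lemma is the feedback form of \cite[Lemma 1]{SB13}.

\begin{lemma}\label{lm:second}
$\Pr\{\calA_n\}=(1-1/M)(1-P_e)$.
\end{lemma}
\begin{proof}
The event $\hat S=S$ is determined by $(S,Y^n)$. On this event, $Z_n>0$ holds exactly when $\tS\neq S$, which has conditional probability $1-1/M$.
\end{proof}

It thus suffices to bound $\Pr\{\calA_n\}$. We use a dual description of $F(c)$.

\begin{lemma}\label{lm:dual}
For every $\eta>0$ there are $s\geq0$ and strictly positive distributions $Q_b$ on $\calY$, $b\in\calX$, such that
\begin{equation}\label{eq:dual}
D(W_a\|Q_b)+s\,c(a,b)\leq F(c)+\eta\qquad\text{for all }a,b.
\end{equation}
\end{lemma}
\begin{proof}
By concavity and the minimax theorem,
\[
F(c)=\inf_{s\geq0}\max_{P_{X\tX}}\big[I(X;Y|\tX)+s\,\E c(X,\tX)\big].
\]
Choose $s$ for which the maximum is at most $F(c)+\eta/2$. Taking $\tX\equiv b$ gives
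\[
\max_P\Big[I(P,W)+s\sum_aP(a)c(a,b)\Big]\leq F(c)+\eta/2.
\]
Let $Q_b'$ be the output distribution of a maximizer. By the Kuhn--Tucker conditions, $D(W_a\|Q_b')+s\,c(a,b)$ is at most the value of this maximum for every $a$. Now take $Q_b(y)=e^{-\eta/2}Q_b'(y)+(1-e^{-\eta/2})/|\calY|$. This increases each divergence by at most $\eta/2$.
\end{proof}

\begin{lemma}\label{lm:spectrum}
For every $R>F(c)$ there are $\beta,E>0$ such that every feedback code with $M\geq e^{nR}$ satisfies
\begin{equation}\label{eq:spectrum}
\Pr\Big\{\hat S=S,\ \sum_{i=1}^nc(X_i,\tX_i)\geq-\beta n\Big\}\leq2e^{-En}.
\end{equation}
\end{lemma}
\begin{proof}
Apply Lemma \ref{lm:dual} with $\eta=(R-F(c))/4$, and choose $\beta>0$ with $s\beta\leq\eta$. Let
\[
J_n=\sum_{i=1}^n\log\frac{W(Y_i|X_i)}{Q_{\tX_i}(Y_i)}.
\]
For each message $\tilde m$, causality implies that $Q^{\tilde m}(y^n)=\prod_iQ_{f_i(\tilde m,y^{i-1})}(y_i)$ is a probability distribution on $\calY^n$. The decision regions $\mathcal{D}_m$ are disjoint, so
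\begin{equation}\label{eq:vh}
\Pr\{\hat S=S,\ J_n\leq\log M-n\eta\}
\leq\frac1{M^2}\sum_{\tilde m}\sum_m\sum_{y^n\in\mathcal{D}_m}Me^{-n\eta}Q^{\tilde m}(y^n)\leq e^{-n\eta}.
\end{equation}
The terms of $J_n$ are almost surely bounded and have conditional means $D(W_{X_i}\|Q_{\tX_i})$. By Azuma's inequality, there is $E'>0$ such that
\begin{equation}\label{eq:Jconc}
J_n\leq\sum_iD(W_{X_i}\|Q_{\tX_i})+n\eta
\end{equation}
except with probability $e^{-E'n}$. On the event in \eqref{eq:spectrum}, \eqref{eq:dual} bounds the right side of \eqref{eq:Jconc} by $n(F(c)+3\eta)\leq\log M-n\eta$. Together with \eqref{eq:vh}, this proves the lemma with $E=\min\{\eta,E'\}$.
\end{proof}

\emph{The bound $F$.} Let $R>F$ and $M\geq e^{nR}$, and apply Lemma \ref{lm:spectrum} with $c=d$. If $Z_n>0$ and $G_n<\beta n$, then $\sum_id(X_i,\tX_i)>-\beta n$. Hence
\begin{equation}\label{eq:strong}
\Pr\{\calA_n\}\leq2e^{-En}+2e^{-\beta^2n/(8\Delta^2)}.
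\end{equation}
By Lemma \ref{lm:second}, $P_e\to1$. This holds for every value of $d^*$.

\emph{The case $d^*=0$.} Let $N_j$ count the indices $i\leq j$ at which $(X_i,\tX_i)$ is not neutral. Suppose that $\Pr\{\calA_n\}\to1$ along a sequence of codes of rate $R>F_0$. Lemma \ref{lm:spectrum} with $c=c_0$ gives $\Pr\{N_n>\beta n\}\to1$.

In this case $d(a,b)\leq0$ for all pairs. Therefore $Z_n>0$ implies
\begin{equation}\label{eq:Gpos}
G_n>\sum_i|d(X_i,\tX_i)|\geq0.
\end{equation}
By \eqref{eq:azuma} and \eqref{eq:Gpos}, the fraction of indices with $d(X_i,\tX_i)<0$ tends to zero in probability. So, with probability tending to one, at least $\beta n/2$ indices carry a non-neutral pair with $d=0$. At each such index, the increment of $G$ has conditional variance at least some $\sigma^2>0$ that depends only on $(W,q)$. It follows that $\E G_n^2\geq\sigma^2\beta n/4$ for large $n$. Also, $\E G_n^4=O(n^2)$ by \eqref{eq:azuma}.

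Since $\E G_n=0$, the Cauchy--Schwarz inequality gives $\frac12\E|G_n|\leq(\E G_n^2\cdot\Pr\{G_n<0\})^{1/2}$. H\"older's inequality gives $(\E|G_n|)^2\geq(\E G_n^2)^3/\E G_n^4$. Thus
\[
\Pr\{G_n<0\}\geq\frac{(\E G_n^2)^2}{4\,\E G_n^4},
\]
which is bounded away from zero. This contradicts $\Pr\{\calA_n\}\to1$, by \eqref{eq:Gpos}.

\emph{The case $d^*<0$.} Every non-neutral pair has $d(a,b)<0$. So there are $\theta>0$ and $\epsilon_0\in(0,1)$ such that all non-neutral pairs satisfy
\[
\sum_yW(y|a)e^{\theta[q(a,y)-q(b,y)]}\leq1-\epsilon_0.
\]
For neutral pairs the sum is $1$. Hence $e^{\theta Z_j}(1-\epsilon_0)^{-N_j}$ is a supermartingale starting at $1$. Almost surely, $Z_n>0$ implies $N_n\geq1$. Markov's inequality gives $\Pr\{\calA_n\}\leq1-\epsilon_0$, and no positive rate is achievable.

\medskip
\textbf{Direct part.} We may assume that the claimed capacity is positive. Fix $P_{X\tX}$ and $0<r<I(X;Y|\tX)$.

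We use the constant composition coding theorem \cite[Ch.~10]{CKbook}: at any rate below $I(P,W)$, and for any types tending to $P$, there are codes of these types with exponentially small maximal error probability. Take a word $\btx\in\calX^k$ whose type tends to $P_{\tX}$ as $k\to\infty$. On the positions where $\btx$ equals $b$, use such a code for $P_{X|\tX=b}$, or a single word if $I(P_{X|\tX=b},W)=0$. For large $k$, this gives words $\bu(1),\dots,\bu(M')\in\calX^k$ with $M'\geq e^{kr}$, and a map $\psi:\calY^k\to\{1,\dots,M'\}$, with two properties.
\begin{itemize}
\item The maximal error probability of $\psi$ is at most $e^{-E_0k}$, for a constant $E_0>0$.
\item All pairs $(\bu(j),\btx)$ have the same joint type. It tends to $P_{X\tX}$ and is supported within the support of $P_{X\tX}$.
\end{itemize}

Fix a pair of letters $(a,b)$. The feedback code has length $n=Lk+\ell$ and messages $m=(m_1,\dots,m_L)\in\{1,\dots,M'\}^L$. It has two stages.

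\emph{The $L$ blocks.} Let $y^{(l)}$ be the output of block $l$. A message is \emph{active} after block $l$ if $m_j=\psi(y^{(j)})$ for all $j\leq l$. Initially all messages are active. In block $l$, the message $m$ sends $\bu(m_l)$ if it was active after block $l-1$, and sends $\btx$ otherwise.

\emph{The closing stage.} After block $L$, exactly one message $m^*$ is active. It sends $a$ at each of the last $\ell$ times. Every other message sends $b$ until the accumulated score of $m^*$ is strictly the largest, and sends $a$ from then on.

Each letter is a function of the message and the past outputs, so this is a feedback code. The decision is made by \eqref{eq:score} alone.

Consider an auxiliary system in which the input is $\bu(S_1),\dots,\bu(S_L),a,\dots,a$, whatever the outputs. We couple it with the real system so that they agree as long as $\psi$ makes no error. In the auxiliary system, define
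\[
B_l=\sum_{i=1}^k\big[q(u_i(S_l),Y^{(l)}_i)-q(\tilde x_i,Y^{(l)}_i)\big],\qquad
\Lambda_j=\sum_{i=Lk+1}^{Lk+j}[q(a,Y_i)-q(b,Y_i)].
\]
Given $S$, all these summands are independent. The random walk $\Lambda$ has drift $d(a,b)$ and is independent of the $L$ blocks.

Suppose that $\psi$ makes no error, which fails with probability at most $Le^{-E_0k}$. Consider a message that first differs from $S$ in component $j$. It sends the same letters as $S$ before block $j$, gains at most $k\Delta$ on $S$ in block $j$, and sends $\btx$ in the later blocks. So after block $L$, no message leads $S$ by more than
\begin{equation}\label{eq:Gamma}
\Gamma=k\Delta+\max_{1\leq j\leq L}\Big(-\sum_{l>j}B_l\Big).
\end{equation}
In the closing stage, $S$ gains $\Lambda_j$ on all other messages at once. As soon as it leads, the score differences stop changing. Thus decoding is correct if
\begin{equation}\label{eq:win}
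\psi\text{ makes no error}\qquad\text{and}\qquad\max_{0\leq j\leq\ell}\Lambda_j>\Gamma.
\end{equation}

\emph{The case $d^*>0$.} Let $P_{X\tX}$ attain $F$ and let $d(a,b)=d^*$. Fix $L$, and set
\[
\lambda=(\Delta+1)/d^*,\qquad k=\lfloor n/(L+\lambda)\rfloor,\qquad\ell=n-Lk\geq\lambda k.
\]
Then $\E[B_l|S]=k\,\E d(X,\tX)+o(k)\geq-o(k)$ and $\E\Lambda_\ell\geq(\Delta+1)k$. By Hoeffding's inequality, outside an event of exponentially small probability we have $B_l\geq-k/(2L)$ for all $l$, and $\Lambda_\ell>(\Delta+\frac12)k$. These inequalities give $\Lambda_\ell>\Gamma$. So $P_e$ is exponentially small, and every rate below $rL/(L+\lambda)$ is achievable. Let $L\to\infty$ and $r\to F$.

\emph{The case $d^*=0$.} Let $P_{X\tX}$ attain $F_0$, and let $(a,b)$ be non-neutral with $d(a,b)=0$. Fix $\alpha\in(0,1)$ and set
\begin{equation}\label{eq:param}
k=\lfloor n^{1/4}\rfloor,\qquad L=\lfloor(1-\alpha)n/k\rfloor,\qquad\ell=n-Lk.
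\end{equation}
The distribution $P_{X\tX}$ is supported on neutral pairs, so $B_l=0$ and $\Gamma=k\Delta=o(\sqrt\ell)$. The steps of $\Lambda$ have mean zero and a variance $v>0$. By the Erd\H{o}s--Kac theorem \cite{EK}, $\max_{j\leq\ell}\Lambda_j/\sqrt{v\ell}$ converges in distribution to the absolute value of a standard normal variable. Since $Le^{-E_0k}\to0$, the probability of \eqref{eq:win} tends to one. Every rate below $(1-\alpha)r$ is therefore achievable. Let $\alpha\to0$ and $r\to F_0$.
\end{proof}

\section{Special Cases and Extensions}\label{sc:special}

We first ask when feedback removes the whole loss due to mismatch. Recall that the LM rate of an input distribution $P$ is the minimum of $I(P,\tilde W)$ over channels $\tilde W$ with $P\tilde W=PW$ and $\E_{P\times\tilde W}\,q\geq\E_{P\times W}\,q$.

\begin{corollary}\label{cr:shannon}
If $d^*>0$, then $\Cfb(W)=C(W)$ if and only if some capacity-achieving $P$ and some letter $b$ satisfy
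\begin{equation}\label{eq:cond}
\sum_aP(a)d(a,b)\geq0.
\end{equation}
In particular, $\Cfb(W)=C(W)$ in each of the following cases:
\begin{enumerate}
\item some capacity-achieving distribution has a positive LM rate;
\item $|\calX|=2$ and $C_q(W)>0$.
\end{enumerate}
\end{corollary}
\begin{proof}
If \eqref{eq:cond} holds, take $X\sim P$ and $\tX\equiv b$ in \eqref{eq:F}. Conversely, if $F=C(W)$, then every conditional distribution $P_{X|\tX=b}$ of a maximizer achieves capacity. Since $\E d(X,\tX)\geq0$, one of them satisfies \eqref{eq:cond}.

If the LM rate of $P$ is positive, the channel with all rows equal to $PW$ is not feasible in its definition. This means that $\sum_{a,b}P(a)P(b)d(a,b)>0$. Hence $d^*>0$, and \eqref{eq:cond} holds strictly for some $b$. This proves the first case.

If $C_q(W)>0$, then some $P$ has a positive LM rate \cite{CN}, so $d(a,b)>0$ for some $a\neq b$. For binary inputs and this $b$, the left side of \eqref{eq:cond} is $P(a)d(a,b)\geq0$ for every $P$.
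\end{proof}

For the erasures-only metric $q(x,y)=1\{W(y|x)>0\}$, every non-neutral pair has $d(a,b)>0$. The capacity is then $C(W)$ if such a pair exists, and zero otherwise, in agreement with \cite{BL}. Two examples show behavior that this metric cannot exhibit.

\begin{itemize}
\item \emph{Three different capacities.} Let $W$ be noiseless on $\mathbb{Z}_4$. Let $q(x,y)=-\varphi(y-x)$, where $\varphi(0)=0$, $\varphi(\pm1)=-1$ and $\varphi(2)=1$. Then $d(a,b)=\varphi(a-b)$ and $d^*=1$. Writing $V=X-\tX$, we see that $F$ is the largest entropy $H(V)$ subject to $\E\varphi(V)\geq0$. For $s\geq0$, this entropy is at most $\log(1+e^s+2e^{-s})$. Equality holds for $e^s=\sqrt2$ and $\Pr\{V=v\}\propto e^{s\varphi(v)}$.

Without feedback, the code $\{0,2\}^n$ has no errors. On the other hand, partition $\mathbb{Z}_4^n$ into the $2^n$ products of the sets $\{0,1\}$ and $\{2,3\}$. Two codewords in the same part are both decoded incorrectly, so at most $2^n$ messages are decoded correctly. Hence
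\[
C_q(W)=\log2\ <\ \Cfb(W)=\log(1+2\sqrt2)\ <\ C(W)=\log4.
\]

\item \emph{Positive capacity with no expected advantage.} Let $W_0=(1,0,0)$ and $W_1=(0,\frac12,\frac12)$, and let $q(0,\cdot)=(0,0,0)$ and $q(1,\cdot)=(0,1,-1)$. Then $d\equiv0$, so $C_q(W)=0$. The pair $(0,1)$ is neutral and $(1,0)$ is not, so $d^*=0$. Taking $\tX\equiv1$ gives $\Cfb(W)=F_0=\log2$.
\end{itemize}

The metric $\log V$ takes the value $-\infty$ when the presumed channel $V$ has zeros. To cover it, let $q:\calX\times\calY\to\mathbb{R}\cup\{-\infty\}$. Let $\calX_0$ be the set of letters $a$ such that $q(a,y)$ is finite whenever $W(y|a)>0$. Let $\calY_0$ be the set of outputs reachable from $\calX_0$.

\begin{theorem}\label{th:inf}
If $\calX_0$ is empty, then $\Cfb(W)=0$. Otherwise:
\begin{enumerate}
\item If $q(b,y)=-\infty$ for some $b\in\calX$ and $y\in\calY_0$, then $\Cfb(W)$ is the Shannon capacity of $W$ with inputs restricted to $\calX_0$.
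\item If $q$ is finite on $\calX\times\calY_0$, then Theorem \ref{th:main} holds with $(a,b)$ and $(X,\tX)$ restricted to $\calX_0\times\calX$ in the definitions of $d^*$, $F$ and $F_0$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\omega$ be the smallest positive entry of $W$, and let $M\geq2$. At the first transmission of a letter outside $\calX_0$, the score of $S$ becomes $-\infty$ with conditional probability at least $\omega$, and this forces an error. So such a letter is sent with probability at most $P_e/\omega$. This settles the case $\calX_0=\emptyset$.

Otherwise, replace every transmitted letter outside $\calX_0$ by a fixed letter of $\calX_0$. Leave the decoder and the rule $\tX_i=f_i(\tS,Y^{i-1})$ unchanged. The joint law of all variables changes by at most $P_e/\omega$ in total variation.

In case 1, the converse now follows because feedback does not increase the Shannon capacity of a DMC \cite{Sha}. For the direct part, use our construction with $L=1$, $\ell=\lceil\sqrt n\rceil$, and a capacity-approaching code over $\calX_0$. Take $b,y$ as in the statement and $a\in\calX_0$ with $W(y|a)>0$. If $\psi$ is correct, the score of $S$ stays finite. It is strictly the largest once $y$ has occurred in the closing stage, which happens with probability tending to one.

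In case 2, reliable codes of positive rate have $\Pr\{\calA_n\}\to1$ in the modified system. Our upper bounds on $\Pr\{\calA_n\}$ used only that $X_i$ is a function of $(S,Y^{i-1})$, that $\tX_i$ is a function of $(\tS,Y^{i-1})$, and that $\hat S$ is a function of $Y^n$. They therefore apply with $(X_i,\tX_i,Y_i)\in\calX_0\times\calX\times\calY_0$. The direct part is unchanged, since its auxiliary system has inputs in $\calX_0$ and hence finite scores.
\end{proof}

The construction also applies to real alphabets. Consider $Y_i=X_i+\xi_i$, where the $\xi_i$ are i.i.d.\ with mean zero and finite variance $\sigma^2$. Impose the power constraint $\sum_if_i(m,y^{i-1})^2\leq n\mathsf{P}$ for all $m$ and $y^n$, where $\mathsf{P}>0$. Without feedback, Gaussian codebooks with nearest neighbor decoding achieve only $\frac12\log(1+\mathsf{P}/\sigma^2)$, whatever the noise distribution \cite{LapNN}.

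\begin{proposition}\label{pr:nn}
With feedback, the capacity of this channel under the metric $q(x,y)=-(y-x)^2$ equals its Shannon capacity.
\end{proposition}
\begin{proof}
Feedback does not increase the Shannon capacity of a memoryless channel under a power constraint, which gives the converse.

For the direct part, take any reliable sequence of block codes $\bu(\cdot)$ of power at most $\mathsf{P}$. Use our construction with fixed $L$, $\btx=0$, $(a,b)=(\sqrt{\mathsf{P}},0)$ and $\lambda=(\sigma^2+1)/\mathsf{P}$. The power constraint holds for every message and output sequence. Let $\xi^{(l)}$ be the noise in block $l$. Since $q\leq0$, the term $k\Delta$ in \eqref{eq:Gamma} can be replaced by $\max_l\|\xi^{(l)}\|^2$, which is $k\sigma^2+o(k)$ in probability. Given $S$, the variable $B_l=\|\bu(S_l)\|^2+2\langle\bu(S_l),\xi^{(l)}\rangle$ has nonnegative mean and variance at most $4k\mathsf{P}\sigma^2$. Finally, $\Lambda_\ell/k\to\sigma^2+1$ in probability. So \eqref{eq:win} has probability tending to one. Let $L\to\infty$.
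\end{proof}

\section{The Second-Order Rate}\label{sc:second}

When \eqref{eq:cond} is strict, the mismatch can be overcome with $O(\log n)$ additional channel uses.

\begin{theorem}\label{th:second}
Let $P$ satisfy $I(P,W)>0$ and $\sum_aP(a)d(a,b)>0$ for some $b$. Put $Q=PW$ and $\imath(x;y)=\log[W(y|x)/Q(y)]$. There is a constant $K$ such that, for all $n,M\geq2$, some feedback code with $M$ messages and length at most $n+K\log n$ satisfies
\begin{equation}\label{eq:second}
P_e\leq\Pr\Big\{\sum_{i=1}^n\imath(X_i;Y_i)<\log M\Big\}+\frac Kn,
\end{equation}
where the pairs $(X_i,Y_i)$ on the right are i.i.d.\ with distribution $P\times W$.
\end{theorem}

The proof is given in the Appendix, in four steps:
\begin{enumerate}
\item The messages are placed on a circle and moved by posterior matching. A message that comes close to a marker point retires and sends $b$ from then on.
\item The position of the true message is uniform given the past outputs, so it is unlikely to retire.
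\item Within $O(\log n)$ steps, everything outside a small arc around the true message collapses onto the marker.
\item Each wrong message therefore copies the true input, is unrestricted for $O(\log n)$ steps, and then loses score at a linear rate.
\end{enumerate}

Let $M_q^*(n,\epsilon)$ be the largest size of a feedback code of length $n$ with $P_e\leq\epsilon$. Let $z_\epsilon$ be the $\epsilon$-quantile of the standard normal distribution.

\begin{corollary}
Suppose that $W$ has a unique capacity-achieving distribution $P$, that $V=\mathrm{Var}\,\imath(X;Y)>0$ under $P\times W$, and that \eqref{eq:cond} is strict for some $b$. Then, for every $\epsilon\in(0,1)$,
\begin{equation}\label{eq:normal}
\log M_q^*(n,\epsilon)=nC(W)+\sqrt{nV}\,z_\epsilon+o(\sqrt n).
\end{equation}
\end{corollary}
\begin{proof}
Apply Theorem \ref{th:second} with $n-\lceil K\log n\rceil$ in place of $n$, and pad the code with a letter common to all messages. The central limit theorem gives the lower bound. For the upper bound, Wagner, Shende and Altu\u{g} \cite{WSA} proved that if all capacity-achieving distributions have the same information variance $V>0$, then \eqref{eq:normal} holds for feedback codes with an optimal decoder.
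\end{proof}

By the proof of Corollary \ref{cr:shannon}, the strictness assumption holds as soon as the LM rate of $P$ is positive, however small it is.

\section{The Strong Converse Property}\label{sc:strong}

We say that the strong converse holds if $P_e\to1$ for every sequence of feedback codes with $M_n\geq e^{nR}$ and $R>\Cfb(W)$. Call $(W,q)$ \emph{trivial} if $q(a,y)\leq q(b,y)$ for all $a,b,y$ with $W(y|a)>0$. In that case $P_e=1$ whenever $M\geq2$.

\begin{theorem}\label{th:strong}
Let $q$ be real-valued and let $(W,q)$ be non-trivial. At every rate above $F$, the probability of correct decoding is exponentially small. At every rate below $F$, there are codes for which it is bounded away from zero. Consequently, the strong converse holds if and only if one of the following is true:
\[
\text{(i) } d^*>0;\qquad\text{(ii) } d^*=0\text{ and }F=F_0;\qquad\text{(iii) } d^*<0\text{ and }F=0.
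\]
\end{theorem}
\begin{proof}
The first assertion follows from \eqref{eq:strong} and Lemma \ref{lm:second}. The last follows from the first two and Theorem \ref{th:main}. For $d^*>0$, the second assertion is part of Theorem \ref{th:main}. In the other two cases we use the construction of the direct part, with $P_{X\tX}$ attaining $F$ and $0<r<F$.

\emph{The case $d^*=0$.} Since $d\leq0$ and $\E d(X,\tX)\geq0$, the distribution $P_{X\tX}$ is supported on pairs with $d=0$. Use the parameters \eqref{eq:param} and a non-neutral pair with $d(a,b)=0$. Given $S$, the summands of the $B_l$ are independent, have mean zero, and are bounded by $\Delta$. By Kolmogorov's maximal inequality, $\max_j|\sum_{l>j}B_l|\leq2\Delta\sqrt n$ with probability at least $3/4$. On this event $\Gamma\leq3\Delta\sqrt n$. By \eqref{eq:win},
\[
1-P_e\geq\big(\tfrac34-Le^{-E_0k}\big)\Pr\{\Lambda_\ell>3\Delta\sqrt n\}.
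\]
Since $\ell/n\to\alpha$, the right side has a positive limit by the central limit theorem. The rate $(1-\alpha)r$ can be taken arbitrarily close to $F$.

\emph{The case $d^*<0$.} Now $P_{X\tX}$ is supported on neutral pairs. By non-triviality, there are $a,b,y_0$ with $W(y_0|a)>0$ and $q(a,y_0)>q(b,y_0)$. Take $L=1$ and a constant $\ell$ with $\ell[q(a,y_0)-q(b,y_0)]>\Delta$. Make one change in the block: after the first time $i$ with $W(y_i|u_i(m))=0$, the message $m$ follows $\btx$. Almost surely this does not happen to $S$.

By neutrality, each message collects the metric $q(\tilde x_i,y_i)$ at all times in the block except at most one, and $S$ does so at all times. So no message leads $S$ by more than $\Delta$ after the block. Decoding is correct if $\psi$ is correct and the last $\ell$ outputs all equal $y_0$. Hence $1-P_e\geq(1-e^{-E_0k})W(y_0|a)^\ell$, where $k=n-\ell$.
\end{proof}

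For example, let $W$ be the binary symmetric channel with crossover probability $1/4$. Let $q(0,0)=q(0,1)=0$, $q(1,0)=3$ and $q(1,1)=-1$. Then $d(1,0)=0$ and $d(0,1)=-2$, and only the diagonal pairs are neutral. So $d^*=0$ and $\Cfb(W)=F_0=0$, while $\tX\equiv0$ gives $F=C(W)$. The strong converse fails at every rate between $0$ and $C(W)$.

\section{Conclusion}\label{sc:con}

The mismatch capacity of a DMC with feedback has a single-letter formula for every additive metric. The converse compares the transmitted message with one independent message from the same code. This single comparison is enough because, with feedback, all discarded messages can be made to send the same letters, so that they act as one competitor.

The quantity $F$ is also the threshold for the strong converse. If a capacity-achieving input has a positive LM rate, then $F$ is the Shannon capacity. Under the usual regularity assumptions, the second-order term is then that of the matched channel as well. We have not determined the second-order term when the constraint in \eqref{eq:F} is active, nor the best rate at a given error probability when the strong converse fails.

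\appendix[Proof of Theorem \ref{th:second}]

By increasing $K$, we may assume that $n$ is larger than any given constant. Let $\gamma=\sum_aP(a)d(a,b)>0$ and $\eta=n^{-3}$. The code has length $n'=n+w+w'$, where the integers $w,w'=O(\log n)$ are chosen below. For a real number $\theta$, let $\|\theta\|$ be its distance to the nearest integer.

\medskip\noindent\textbf{Step 1: The code.}
Split $[0,1)$ into consecutive intervals of lengths $P(a)$, placing letters with equal rows $W_a$ next to each other. Let $\chi(\theta)$ be the letter whose interval contains $\theta\bmod1$. For $Q(y)>0$, define
\[
T_y(\theta)=\int_0^\theta\frac{W(y|\chi(v))}{Q(y)}\,dv,\qquad\theta\in\mathbb{R}.
\]
For $Q(y)=0$, let $T_y$ be the identity. Each $T_y$ is continuous, nondecreasing and piecewise linear, and $T_y(\theta+1)=T_y(\theta)+1$.

Let $U_0,\dots,U_{n'}$ be independent and uniform on $[0,1)$. The positions of the messages and of a marker $\zeta$ are
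\begin{align*}
\theta_0(m)&=U_0+m/M,&\theta_t(m)&=T_{Y_t}(\theta_{t-1}(m)+U_t),\\
\zeta_0&=0,&\zeta_t&=T_{Y_t}(\zeta_{t-1}+U_t).
\end{align*}
At time $t$, the message $m$ sends $b$ if $\|\theta_s(m)-\zeta_s\|\leq\eta$ for some $s<t$; we then call it \emph{retired}. Otherwise it sends $\chi(\theta_{t-1}(m)+U_t)$. Each value of $(U_0,\dots,U_{n'})$ gives a feedback code, so it suffices to prove \eqref{eq:second} on average.

We analyze the auxiliary system in which the transmitted message ignores retirement. It agrees with the real system until $S$ retires. Write $\Theta_t=\theta_t(S)$, and let $T_{t,s}$ be the composed map that takes positions at time $t$ to positions at time $s\geq t$.

\medskip\noindent\textbf{Step 2: The position of the true message.}
The variable $(\Theta_{t-1}+U_t)\bmod1$ is uniform and independent of the past. So the pairs $(X_t,Y_t)$ are i.i.d.\ with distribution $P\times W$.

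Let $\calF_t$ be generated by $(U_1,\dots,U_t,Y^t)$, which excludes $U_0$. We claim that $\Theta_t\bmod1$ is uniform given $\calF_t$. This is clear for $t=0$. If it holds at time $t-1$, then by Bayes' rule $(\Theta_{t-1}+U_t)\bmod1$ has the continuous distribution function $T_{Y_t}$ given $\calF_t$. Its image under $T_{Y_t}$ is therefore uniform.

Similarly, for $s\geq t$, the density of $\Theta_t\bmod1$ given $\calF_s$ is proportional to
\[
\prod_{i=t+1}^s\frac{W\big(Y_i\,|\,\chi(T_{t,i-1}(\theta)+U_i)\big)}{Q(Y_i)}.
\]
At all but finitely many $\theta\in[0,1)$, this product is the slope of $T_{t,s}$, so it integrates to one. Thus, for an interval $J\subset[0,1)$,
\begin{equation}\label{eq:post}
p_s(J):=\Pr\{\Theta_t\bmod1\in J\,|\,\calF_s\}=\text{length of }T_{t,s}(J).
\end{equation}
Moreover, given $\calF_s$ and the event $\Theta_t\bmod1\in J$, the position $\Theta_s$ is uniform on $T_{t,s}(J)$ modulo $1$.

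\medskip\noindent\textbf{Step 3: Contraction.}
For $p\in(0,1)$, let
\[
Q_{p,v}=\frac1p\int_v^{v+p}W_{\chi(u)}\,du,\qquad\tau(p)=\int_0^1\|Q_{p,v}-Q\|_1^2\,dv.
\]
The function $\tau$ is continuous on $(0,\frac12]$. Its limit at $0$ is $\sum_aP(a)\|W_a-Q\|_1^2$, which is positive because $I(P,W)>0$. If $\tau(p)=0$, differentiation in $v$ gives $W_{\chi(v+p)}=W_{\chi(v)}$ almost everywhere. This is impossible, since each distinct row occupies a single proper arc of the circle, and no nontrivial rotation preserves such an arc. Hence
\[
\kappa:=1-\tfrac18\inf_{0<p\leq1/2}\tau(p)<1.
\]

Fix $t$ and $J$, and suppose that $p=p_s(J)\in(0,1)$. Given $\calF_s$ and $U_{s+1}$, let $Q^{1}$ and $Q^{0}$ be the distributions of $Y_{s+1}$ conditioned on $\Theta_t\bmod1\in J$ and on its complement. By Step 2, $Q^1=Q_{p,v}$ and $Q^0=Q_{1-p,v+p}$, where the shift $U_{s+1}$ makes $v$ uniform modulo $1$. Also $pQ^1+(1-p)Q^0=Q$, so $\|Q^1-Q^0\|_1$ is at least $\|Q^1-Q\|_1$ and at least $\|Q^0-Q\|_1$. Bayes' rule and the inequality $\sum_y\sqrt{Q^1(y)Q^0(y)}\leq1-\frac18\|Q^1-Q^0\|_1^2$ give
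\begin{equation}\label{eq:contract}
\E\Big[\sqrt{p_{s+1}(1-p_{s+1})}\,\Big|\,\calF_s\Big]
=\sqrt{p(1-p)}\ \E\Big[\sum_y\sqrt{Q^1(y)Q^0(y)}\,\Big|\,\calF_s\Big]\leq\kappa\sqrt{p(1-p)}.
\end{equation}
If $p\in\{0,1\}$, then $p_{s+1}=p$ and the same bound holds.

Partition $[0,1)$ into $1/\eta$ intervals of length $\eta$, and let $J^*$ be the one that contains $\Theta_t\bmod1$. We have $p_t(J)=\eta$ and $p\cdot1\{p<1-\eta\}\leq\sqrt{p(1-p)/\eta}$. Iterating \eqref{eq:contract},
\begin{equation}\label{eq:cell}
\Pr\{p_{t+w}(J^*)<1-\eta\}=\sum_J\E\big[p_{t+w}(J)\,1\{p_{t+w}(J)<1-\eta\}\big]\leq\kappa^w/\eta.
\end{equation}
Choose $w=O(\log n)$ with $\kappa^w\leq n^{-5}$. Then choose $w'=O(\log n)$ with $w'\gamma/2\geq w\Delta$ and $e^{-w'\gamma^2/(8\Delta^2)}\leq n^{-2}$.

\medskip\noindent\textbf{Step 4: The error probability.}
Consider the following events.
\begin{align*}
\calE_1:&\quad\|\Theta_t-\zeta_t\|>2\eta\ \text{ for }0\leq t\leq n';\\
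\calE_2:&\quad\chi\text{ is constant on }[\Theta_{t-1}+U_t-\eta,\ \Theta_{t-1}+U_t+\eta]\ \text{ for }1\leq t\leq n';\\
\calE_3:&\quad T_{t,t+w}(\Theta_t+\eta)-T_{t,t+w}(\Theta_t-\eta)\geq1-\eta\ \text{ for }0\leq t\leq n;\\
\calE_4:&\quad\textstyle\sum_{i=t+w+1}^{n'}[q(X_i,Y_i)-q(b,Y_i)]>w\Delta\ \text{ for }0\leq t\leq n;\\
\calE_5:&\quad\textstyle\sum_{i=1}^n\imath(X_i;Y_i)\geq\log M.
\end{align*}
The marker $\zeta_t$ is $\calF_t$-measurable. By Step 2, $\calE_1$ fails with probability at most $4\eta(n'+1)$, and $\calE_2$ fails with probability at most $2|\calX|\eta n'$. The interval $[\Theta_t-\eta,\Theta_t+\eta]$ contains an integer translate of $J^*$, so \eqref{eq:post} and \eqref{eq:cell} show that $\calE_3$ fails with probability at most $(n+1)/n^2$. Each sum in $\calE_4$ has at least $w'$ i.i.d.\ terms of mean $\gamma$. By Hoeffding's inequality, $\calE_4$ fails with probability at most $(n+1)/n^2$. These four bounds add up to $O(1/n)$.

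Assume that all five events occur. By $\calE_1$, the message $S$ never retires, so the real and auxiliary systems agree. Fix $m\neq S$ and put $\rho_s=\|\theta_s(m)-\Theta_s\|$, so that $\rho_0\geq1/M$. If $\rho_{s-1}\leq\eta$, then $\calE_2$ gives
\[
\rho_s=\rho_{s-1}e^{\imath(X_s;Y_s)},
\]
because the right side is below $\frac12$ for large $n$. If $\rho_s\leq\eta$ held for all $s\leq n$, then $\calE_5$ would give $\rho_n\geq1$, which is impossible. So there is a first time $t\leq n$ with $\rho_t>\eta$.

For $s<t$ we have $\rho_s\leq\eta$, and hence $\|\theta_s(m)-\zeta_s\|>\eta$ by $\calE_1$. Thus $m$ is not retired at times $1,\dots,t$, and by $\calE_2$ it sends the same letters as $S$ at those times.

At time $t$, both $\theta_t(m)$ and $\zeta_t$ have integer translates in $[\Theta_t+\eta,\ \Theta_t+1-\eta]$. By $\calE_3$, the image of this interval under $T_{t,t+w}$ has length at most $\eta$. So $\|\theta_{t+w}(m)-\zeta_{t+w}\|\leq\eta$, and $m$ sends $b$ at all times after $t+w$. By $\calE_4$,
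\[
q_{n'}(S,Y^{n'})-q_{n'}(m,Y^{n'})\geq-w\Delta+\sum_{i=t+w+1}^{n'}[q(X_i,Y_i)-q(b,Y_i)]>0.
\]
This holds for every $m\neq S$, so decoding is correct. Hence $P_e\leq\Pr\{\calE_5^c\}+O(1/n)$, which is \eqref{eq:second}. \hfill$\square$

\end{document}
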